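\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\nc}{\newcommand}
\nc{\C}{\mathbb C}
\nc{\g}{\mathfrak g}
\nc{\h}{\mathfrak h}
\nc{\n}{\mathfrak n}
\nc{\fa}{\mathfrak a}
\nc{\fb}{\mathfrak b}
\nc{\iw}{\mathfrak i}
\nc{\fl}{\mathfrak l}
\nc{\fu}{\mathfrak u}
\nc{\m}{\mathfrak m}
\nc{\Sym}{\operatorname{Sym}}
\nc{\Harr}{\operatorname{Harr}}
\nc{\Lemma}{{\bf Lemma:}\ }
\nc{\Theorem}{{\bf Theorem:}\ }
\nc{\Prop}{{\bf Proposition:}\ }
\nc{\Cor}{{\bf Corollary:}\ }
\nc{\Rem}{{\bf Remark:}\ }
\nc{\pf}{\par\medskip\noindent{\bf Proof.}\ }

\title{Cohomology of current algebras on the double line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

The cohomology of the current algebra $\g\otimes R$ of a complex simple Lie
algebra is understood for only a short list of rings $R$. Garland and Lepowsky
treated $R=\C[z]$ (see [GL]). Fishel, Grojnowski and Teleman treated
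$\C[z]/(z^k)$ and $\C[z,s]$ with $s$ odd (see [FGT]). In all these cases the
cohomology ring is free. The double line $\C[z,w]/(w^2)$, with $w$ even,
behaves differently. The ring
$$
H(\g)=H^{\bullet}\bigl(\g[z,w]/(w^2),\g\bigr)
$$
is the BRST cohomology of a classical $bc$-system. It is the algebra of
perturbative local operators in the holomorphic-topological twist of pure
$N=2$ gauge theory. By a theorem of Niu it also computes the self-extensions
of the unit in the category of equivariant coherent sheaves on the affine
Grassmannian (see [N]).

Recently Khan [Kh] computed $H(\mathfrak{sl}_2)$ and the limit of
$H(\mathfrak{sl}_N)$ as $N\to\infty$. For finite $N$ he proved that the stress
tensor $X$ satisfies $X^N=0$ and $X^{N-1}\ne0$. He left open the problem of
finding a complete set of relations in higher rank ([Kh], 1.3).

\subsection{}\label{intro}
The ring $H(\g)$ is graded by a charge, defined below. For every $\g$ we prove
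that its cochain algebra needs only finitely many generators, relations and
higher syzygies of each charge, and we give explicit bounds for them. In charge
zero we solve the problem of relations completely.

Let $A$ be the algebra of polynomial relative cochains, with differential $Q$:
$$
A=\Lambda\bigl(b_j^a,\ c_k^a\ \big|\ j\ge0,\ k\ge1\bigr)^{\g}.
$$
Here $b_j^a$ and $c_k^a$ are dual to $x_awz^j$ and $x_az^k$, for an orthonormal
basis $x_a$ of $\g$. A monomial with $n$ factors $b$ and $p$ factors $c$ has
{\it $w$-degree} $n$ and {\it charge} $r=n-p$. The sum $e$ of its lower indices
is its {\it $z$-degree}, and $n+e$ is its {\it spin}. The differential
preserves $n$ and $e$ and lowers $r$ by one. The transpose of
$\partial/\partial z$ is a derivation $\partial$ of $A$ commuting with $Q$.
The stress tensor is the cocycle $X=\sum_ab_0^ac_1^a$. We write $h$ for the
{\it dual} Coxeter number of $\g$.

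\subsubsection{}\label{thmA}
\Theorem There is a graded vector space $E$ and a quasi-isomorphism of
commutative dg algebras
$$
M=\bigl(\Sym(\C[\partial]\otimes E),Q\bigr)\longrightarrow A,
$$
preserving the gradings and commuting with $\partial$, such that $Q(E)$ consists
of decomposable elements and the following holds.

(i) The space $E$ is finite dimensional in each charge. A nonzero element of
$E$ of $w$-degree $n$, charge $r$ and $z$-degree $e$ satisfies
$$
1\le n\le\frac{h(r+1)}2,\qquad n-r\le e\le1+\frac{n(n-1)}h .
$$

(ii) In charge $0$ the space $E$ is spanned by $X$. In charge $1$ it is spanned
by one element $\xi$, and $Q\xi=X^h$.
\medskip

The element $\xi$ has $n=e=h$, so both upper bounds in (i) are attained for
every $\g$.

\subsubsection{}\label{thmB}
\Theorem The ring $H(\g)$ vanishes in negative charge. Its component of charge
zero is
$$
\C[X,\partial X,\partial^2X,\ldots]\big/
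\bigl(\partial^k(X^h)\ \big|\ k\ge0\bigr).
$$
The Hilbert series of this component with respect to spin is
$$
\prod_{\substack{j\ge1\\ j\not\equiv0,\pm1\ (\mathrm{mod}\ 2h+1)}}
\frac1{1-q^j}.
$$

This product is the vacuum character of the $(2,2h+1)$ Virasoro minimal model.
We do not list the generators of charge $\ge2$, and so we do not obtain a closed
formula for $H(\g)$ in positive charge.

\subsection{}
Three ideas are taken from Khan's treatment of $\mathfrak{sl}_2$: viewing the
chains as modules over symmetric polynomials, factorizing these modules, and
using depth. Factorization of current algebra cohomology goes back to Teleman
[T], and our proof of it imitates Demazure's proof of Bott's theorem [D]. The
principle that factorization forces the Koszul dual object to live on the
diagonal is due to Beilinson--Drinfeld and Francis--Gaitsgory (see [BD], [FG]).

The ingredient that makes arbitrary rank accessible is
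Proposition~\ref{estimate}. It bounds the homological degrees in which
constituents of $\g^{\otimes n}$ can appear in the Garland--Lepowsky theorem.
In particular it leaves room for just one relation among the derivatives of $X$.
This relation has to be present, because $X$ is nilpotent.

\subsection{}
The estimate is proved in Section 2 and factorization in Section 3. Section 4
combines them and ends with the proofs of both theorems. As a by-product,
Appendix~A identifies the lowest spin part of Theorem~\ref{thmB} with the
statement conjectured by Cachazo, Douglas, Seiberg and Witten.

\section*{Notation}

\begin{itemize}
\item $\h\subset\fb\subset\g$ are a Cartan and a Borel subalgebra, and $W$ is
the Weyl group.
\item $e_\alpha$ are root vectors, $\alpha_i$ ($i\ge1$) are the simple roots,
$\theta$ is the highest root, and $\rho$ is the half-sum of the positive roots.
\item $(\ ,\ )$ is the invariant form with $(\theta,\theta)=2$. Thus
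$(\rho,\theta)=h-1$ and $\sum_{\alpha>0}(\alpha,\mu)^2=h|\mu|^2$.
\item $Y$ is the coroot lattice, embedded in $\h^*$ by means of the form.
\item $V(\lambda)$ is the simple $\g$-module of highest weight $\lambda$.
\item $\n=z\g[z]$ and $\fa=\g[z,w]/(w^2)$.
\item $R_n=\C[t_1,\ldots,t_n]^{S_n}$ and $\pi_m=\sum_it_i^m$. Each $t_i$ has
$z$-degree $1$.
\item $\m_D\subset R_n$ is the maximal ideal of an effective divisor $D$ of
degree $n$ on $\C$.
\item $H^j_0$ is local (hyper)cohomology with support at the origin of
$\operatorname{Spec}R_n$.
\end{itemize}

\section{Homology of $z\g[z]$ and tensor powers of $\g$}

\subsection{}
Let $\Pi$ be the set of dominant weights $\lambda$ with
$\lambda+\rho\in W\rho+hY$. For $\lambda\in\Pi$ and $\alpha>0$ put
$$
k_\alpha=\Bigl\lfloor\frac{(\lambda+\rho,\alpha)}h\Bigr\rfloor,\qquad
\ell(\lambda)=\sum_{\alpha>0}k_\alpha,\qquad
d(\lambda)=\frac{|\lambda|^2+2(\lambda,\rho)}{2h}.
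$$

\subsubsection{}\label{GL}
\Theorem (see [GL]; also [Ku1], 3.2, and [K2])
The $\g$-module $H_p(\n)$ is the direct sum of the modules $V(\lambda)$ with
$\lambda\in\Pi$ and $\ell(\lambda)=p$, each taken once. The summand $V(\lambda)$
has $z$-degree $d(\lambda)$, and its highest vector is the class of
$\bigwedge_{\alpha>0}\bigwedge_{j=1}^{k_\alpha}e_\alpha z^j$. \qed
\medskip

Reading off the weight and the $z$-degree of this vector, we get
\begin{equation}\label{sums}
\lambda=\sum_{\alpha>0}k_\alpha\alpha,\qquad
2d(\lambda)=\sum_{\alpha>0}k_\alpha(k_\alpha+1).
\end{equation}
Hence $d(\lambda)$ is an integer and $d(\lambda)\ge\ell(\lambda)$, with equality
exactly when all $k_\alpha\le1$.

\subsubsection{}\label{small}
\Lemma Let $N$ be a $\g[z]$-module which is locally finite over $\g$. The
relative chain complex $C_\bullet(\g[z],\g;N)$ is homotopy equivalent,
functorially in $N$, to a complex with terms $(H_p(\n)\otimes N)_\g$. If $N$ is
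graded, the equivalence preserves $z$-degrees.
\pf
The standard resolution $\Lambda^\bullet\n\otimes U(\n)$ of the trivial right
$\n$-module is homotopy equivalent to the minimal graded free resolution, whose
terms are $H_p(\n)\otimes U(\n)$. Since $\g$ acts semisimply, all the maps can be
chosen $\g$-equivariant. Apply the functor $(-\otimes_{U(\n)}N)_\g$. \qed
\medskip

In particular $H_\bullet(\g[z],\g;\C)=\C$, and the total homology is finite
dimensional whenever $N$ is.

\subsection{}\label{estimate}
\Prop Let $\lambda\in\Pi$ and $n\ge1$, and suppose that $V(\lambda)$ occurs in
$\g^{\otimes n}$.

(i) We have $\ell(\lambda)\le2n-2n/h$ and $d(\lambda)\le n+n(n-1)/h$.

(ii) Suppose that $n\ge2$ and $\ell(\lambda)\ge2n-2$. Then $\ell(\lambda)=2n-2$,
and one of the following holds:

\qquad(a) $n=h$ and $\lambda=h\theta$;

\qquad(b) $n=2<h$, $d(\lambda)=2$, and $V(\lambda)$ does not occur in $S^2\g$.
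\pf
Write $\ell=\ell(\lambda)$ and $d=d(\lambda)$. Since $n\theta-\lambda$ is a sum
of positive roots and $\rho,\lambda,\theta$ are dominant,
\begin{equation}\label{dom}
(\lambda,\rho)\le n(h-1),\qquad|\lambda|^2\le n(\lambda,\theta)\le2n^2 .
\end{equation}
The first inequality is strict unless $\lambda=n\theta$.

(i) The bound for $d$ follows from \eqref{dom}. By \eqref{sums} and the
Cauchy--Schwarz inequality,
$$
|\lambda|^2=\sum_{\alpha>0}k_\alpha(\alpha,\lambda)\le
\Bigl(\sum_{\alpha>0}k_\alpha^2\Bigr)^{1/2}h^{1/2}|\lambda| .
$$
Therefore
$$
|\lambda|^2\le h\sum_{\alpha>0}k_\alpha^2=h(2d-\ell)
=|\lambda|^2+2(\lambda,\rho)-h\ell .
$$
Together with \eqref{dom} this gives
\begin{equation}\label{len}
h\ell\le2(\lambda,\rho)\le2n(h-1).
\end{equation}

(ii) By (i) we have $n\le h$. If $n=h$, then equality holds throughout
\eqref{len}, and we are in case (a).

Let $n<h$. By (i), $2n-2\le\ell\le d<2n-1$. So $\ell=d=2n-2$ and all
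$k_\alpha\le1$. From $k_\theta\le1$ we get $(\lambda,\theta)\le h$. Since
$\lambda$ is a sum of $2n-2$ distinct roots, and $(\alpha,\theta)\le1$ for
$\alpha\ne\theta$, we also get $(\lambda,\theta)\le2n-1$. Now \eqref{dom} yields
$$
2h(n-2)+2n\le2hd-2(\lambda,\rho)=|\lambda|^2\le n\min(h,2n-1).
$$
For $n\ge4$ the left side exceeds $nh$. For $n=3$ the inequality requires both
$h\ge6$ and $2h\le9$. Hence $n=2$.

The function $\alpha\mapsto k_\alpha$ is nondecreasing for the usual order on
roots. So the two roots with $k_\alpha=1$ are $\theta$ and $\theta-\alpha_i$, for
some $i$ with $(\theta,\alpha_i)>0$. The weight $\lambda=2\theta-\alpha_i$ has
multiplicity one in $S^2\g$ and is a weight of $V(2\theta)\subset S^2\g$. Thus
$V(\lambda)$ does not occur in $S^2\g$. \qed

\section{Factorization}

For two modules $N,N'$ over a Lie algebra, the diagonal of the Lie algebra
induces a map of relative chain complexes
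$\Delta:C_\bullet(N\otimes N')\to C_\bullet(N)\otimes C_\bullet(N')$. Its
transpose is the cup product.

\subsection{}\label{fact}
\Prop Let $a\in\C$, and let $N,N'$ be finite dimensional $\g[z]$-modules. Assume
that $N$ is killed by $(z-a)^k\g[z]$ for some $k$, and that $N'$ is killed by
$f\g[z]$ for a polynomial $f$ with $f(a)\ne0$. Then
$$
\Delta:H_\bullet(\g[z],\g;N\otimes N')\longrightarrow
H_\bullet(\g[z],\g;N)\otimes H_\bullet(\g[z],\g;N')
$$
is an isomorphism.
\medskip

The proof occupies the rest of the section. Put $u=z-a$ and
$\iw=\fb\oplus u\g[z]$. Since $u$ is invertible modulo $f$, the action on $N'$
extends to $\g[u,u^{-1}]$.

\subsubsection{}\label{iwahori}
For a locally finite $\g$-module $U$, the Bott--Kostant theorem says that
$H_\bullet(\fb,\h;U)$ is $U_\g$, placed in degree zero. Apply this to the terms of
the chain complex of the ideal $u\g[z]$. We see that the natural map
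$$
H_\bullet(\iw,\h;N)\longrightarrow H_\bullet(\g[z],\g;N)
$$
is an isomorphism for every finite dimensional $\g[z]$-module $N$. It commutes
with $\Delta$, so we may replace the pair $(\g[z],\g)$ by $(\iw,\h)$.

Fix $N'$. Call a finite dimensional $\h$-semisimple $\iw$-module $K$ {\it good} if
$$
\Delta:H_\bullet(\iw,\h;K\otimes N')\longrightarrow
H_\bullet(\iw,\h;K)\otimes H_\bullet(\iw,\h;N')
$$
is an isomorphism. If two terms of a short exact sequence are good, so is the
third. The trivial module is good, because $H_\bullet(\iw,\h;\C)=\C$.

\subsubsection{}
Put $\alpha_0=-\theta$, $e_0=e_{-\theta}u$ and $f_0=e_\theta u^{-1}$. For $i\ge1$
put $e_i=e_{\alpha_i}$ and $f_i=e_{-\alpha_i}$. For each $i\ge0$ the minimal
parahoric subalgebra $\iw\oplus\C f_i\subset\g[u,u^{-1}]$ is a semidirect product
$\fl_i\ltimes\fu_i$. Here $\fl_i=\C f_i\oplus\h\oplus\C e_i$ acts locally finitely
on $\fu_i$, and $\iw=\h\oplus\C e_i\oplus\fu_i$.

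Denote by $\C_\mu$ the character of $\iw$ of weight $\mu$. For an integral weight
$\mu$ with $m=\langle\mu,\alpha_i^\vee\rangle\ge-1$, let $L$ be the simple
$\fl_i$-module of highest weight $\mu+\alpha_i/2$, with $\fu_i$ acting by zero. Set
$$
K_i(\mu)=L\otimes\C_{-\alpha_i/2}.
$$
This $\iw$-module has weights $\mu,\mu-\alpha_i,\ldots,\mu-(m+1)\alpha_i$, and
$e_i$ acts on it by a single Jordan block.

\subsubsection{}\label{string}
\Lemma The module $K_i(\mu)$ is good.
\pf
Let $P$ be $L$ or $L\otimes N'$. Then $C_\bullet(\fu_i;P)$ is a complex of locally
finite $\fl_i$-modules. The complex $C_\bullet(\iw,\h;P\otimes\C_{-\alpha_i/2})$ is
the cone of the map $e_i$ from the part of $C_\bullet(\fu_i;P)$ of weight
$-\alpha_i/2$ to the part of weight $\alpha_i/2$. These weights take the values
$-1$ and $1$ on $\alpha_i^\vee$, so the map is bijective. Thus the source and the
target of $\Delta$ both vanish. \qed

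\subsubsection{}
{\bf Proof of Proposition~\ref{fact}.}
If $\langle\mu,\alpha_i^\vee\rangle=-1$, then $\C_\mu=K_i(\mu)$ is good. Suppose
that $m=\langle\mu,\alpha_i^\vee\rangle\ge0$, and put
$s_i\cdot\mu=\mu-(m+1)\alpha_i$. The module $K_i(\mu)$ has a filtration with
quotients
$$
\C_\mu,\qquad K_i(\mu-\alpha_i),\qquad\C_{s_i\cdot\mu},
$$
where the middle one is omitted if $m=0$. By Lemma~\ref{string}, $\C_\mu$ is good
if and only if $\C_{s_i\cdot\mu}$ is good.

The reflections $s_i$ generate the group $W\ltimes hY$, acting on $\mu+\rho$.
Every orbit meets the closed fundamental alcove, which is given by
$\langle\mu,\alpha_i^\vee\rangle\ge-1$ for all $i\ge0$. An integral weight in this
alcove either satisfies $\langle\mu,\alpha_i^\vee\rangle=-1$ for some $i$, or is
dominant with $(\mu,\theta)\le0$ and hence zero. So $\C_\mu$ is good for every
integral $\mu$.

The algebra $\iw$ acts on $N$ through a finite dimensional solvable quotient, and
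$\iw/[\iw,\iw]=\h$. Hence $N$ has a filtration with quotients $\C_\mu$, $\mu$
integral. It follows that $N$ is good. \qed

\section{The minimal model}

\subsection{}\label{chains}
We work with the relative chain coalgebra of $(\fa,\g)$, which is the graded dual
of $A$. Its component of $w$-degree $n$ is
$$
C_n=C_\bullet\bigl(\g[z],\g;\Lambda^n(\g[t])\bigr),\qquad
\Lambda^n(\g[t])=\bigl(\g^{\otimes n}\otimes\C[t_1,\ldots,t_n]\bigr)^{\rm sgn}.
$$
We grade $C_n$ cohomologically by the charge $r=n-p$, so that its differential
raises $r$ by one. The charge has the same parity as the total chain degree $n+p$.
Elements of charge $r$ have $z$-degree at least $n-r$.

The derivations $z^mw\,\partial/\partial w$ and $\partial/\partial z$ of $\fa$ kill
$\g$, so they act on the relative chains by coderivations commuting with the
differential. The first one acts on $C_n$ as multiplication by $\pi_m$. The second
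one will again be denoted by $\partial$. It lowers the $z$-degree, and
$[\partial,\pi_m]=m\pi_{m-1}$, with $\pi_0=n$.

Thus $C_n$ is a complex of free $R_n$-modules, and the coproduct
$C_{n'+n''}\to C_{n'}\otimes C_{n''}$ is linear over
$R_{n'+n''}\subset R_{n'}\otimes R_{n''}$. By Lemma~\ref{small}, $C_n$ is homotopy
equivalent over $R_n$ to a bounded complex $F_n$ of finitely generated graded free
modules. The term of $F_n$ of charge $n-p$ is
$$
F_{n,p}=\bigl(H_p(\n)\otimes\Lambda^n(\g[t])\bigr)_\g .
$$
In particular $F_0=\C$, and $F_1$ is a single free module of rank one, generated
in charge $0$ and $z$-degree $1$.

\subsubsection{}\label{local}
\Lemma Let $n\ge1$.

(i) $H^j_0(C_n)=0$ for $j<2n/h$. For every $j$, all $z$-degrees in $H_0^j(C_n)$ are
at most $n(n-1)/h$.

(ii) $H^1_0(C_n)=0$ for $n\ge2$, and $H^2_0(C_n)=0$ for $n\ne2,h$.

(iii) If $h>2$, all $z$-degrees in $H^2_0(C_2)$ are negative.

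(iv) $H^2_0(C_h)$ embeds in an $R_h$-module whose socle is one dimensional and has
$z$-degree $h-1$.
\pf
A free $R_n$-module has local cohomology only in degree $n$. So $H_0^\bullet(C_n)$
is the cohomology of a complex with the term $H_0^n(F_{n,p})$ in degree $2n-p$.

The module $F_{n,p}$ is a direct summand of
$(H_p(\n)\otimes\g^{\otimes n})_\g\otimes\C[t_1,\ldots,t_n]$. Since $\g$ is
self-dual, only those $V(\lambda)$ which occur in $\g^{\otimes n}$ contribute. The
$z$-degrees in $H_0^n(\C[t_1,\ldots,t_n])$ are at most $-n$. Hence (i) and (ii)
follow from Proposition~\ref{estimate} and the description of $F_1$. The same
proposition shows that $F_{n,p}=0$ for $p>2n-2$ when $n\ge2$, so that
$$
H^2_0(C_n)\subset H_0^n(F_{n,2n-2}).
$$

The module $H^n_0(R_n)$ has a one dimensional socle, which lies in its top
$z$-degree $-n(n+1)/2$. If $h>2$, case (b) of Proposition~\ref{estimate} shows that
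$F_{2,2}$ is generated in $z$-degree $2$. The $z$-degrees in $H_0^2(F_{2,2})$ are
then at most $2-3$, which proves (iii).

The module $V(h\theta)$ occurs once in $\g^{\otimes h}$, inside $S^h\g$. We have
$h\theta\in\Pi$, $\ell(h\theta)=2h-2$ and $d(h\theta)=2h-1$. By case (a),
$F_{h,2h-2}$ is the module of antisymmetric polynomials with $z$-degrees raised by
$2h-1$. It is free of rank one, and the socle of its local cohomology has
$z$-degree
$$
2h-1+\frac{h(h-1)}2-\frac{h(h+1)}2=h-1.\qed
$$

\subsection{}\label{harrison}
Let $B=\C\oplus\overline B$ be a commutative dg algebra, where $\overline B$ has an
auxiliary grading by positive integers or by nonzero effective divisors. Its
Harrison complex is the cofree Lie coalgebra on the suspension of $\overline B$,
with the bar differential. We shift it so that its term of length one is
$\overline B$, and we denote its homology by $\Harr(B)$. We use three standard
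facts, valid in characteristic zero (see [Q], [LV]):

\qquad(a) $\Harr$ is invariant under quasi-isomorphisms;

\qquad(b) $\Harr(\Sym U,Q)=U$ if $Q(U)$ consists of decomposable elements;

\qquad(c) $\Harr(B'\otimes B'')=\Harr(B')\oplus\Harr(B'')$.
\medskip

Since $F_0=\C$, we may replace the part of $A$ of $w$-degree zero by $\C$. This
gives a quasi-isomorphic subalgebra $A'\subset A$. Let $L_n$ be the graded dual of
the part of $w$-degree $n$ of the Harrison complex of $A'$. The coderivations of
\ref{chains} make $L_n$ a complex of $R_n$-modules with a compatible action of
$\partial$.

The complex $L_n$ has a finite filtration by length $k$. Its graded pieces are
direct summands of finite sums of the complexes
\begin{equation}\label{pieces}
(C_{n_1}\otimes\cdots\otimes C_{n_k})[1-k],\qquad n_1+\cdots+n_k=n,\quad n_i\ge1 .
\end{equation}
The terms with $k\ge2$ form a subcomplex, and the quotient is $C_n$. Put
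$$
P_n^r=H^r(L_n),\qquad P_n=\bigoplus_rP_n^r .
$$
Thus $P_n$ is dual to $\Harr(A')_n$. By \eqref{pieces}, all $z$-degrees in $P_n^r$
are at least $n-r$.

The ring $R_{n_1}\otimes\cdots\otimes R_{n_k}$ is finite and free over $R_n$. So
$L_n$ is a bounded above complex of projective modules, and $P_n$ is finitely
generated. Since $R_n$ is regular, $L_n$ is homotopy equivalent to a bounded
complex of finitely generated projective modules.

\subsubsection{}\label{support}
\Prop The $R_n$-module $P_n$ is supported on the small diagonal
$\{n[a]\mid a\in\C\}$.
\pf
For an $R_n$-module $K$ and a divisor $D$ of degree $n$, let $K^{(D)}$ be the space
of linear functionals on $K$ that vanish on $\m_D^jK$ for some $j$. On finitely
generated modules this functor is exact, and $K^{(D)}=0$ if and only if $D$ lies
outside the support of $K$. Hence $H(L_n^{(D)})=P_n^{(D)}$.

The transposed coproduct makes
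$$
B=\C\oplus\bigoplus_{D\ne0}C_{\deg D}^{(D)}
$$
a commutative dg algebra graded by effective divisors. The component of degree $D$
of its Harrison complex maps naturally to $L_n^{(D)}$. This map is a
quasi-isomorphism. Indeed, we may check this on the pieces \eqref{pieces} and
replace each $C_{n_i}$ by $F_{n_i}$. Then it becomes the equality
$$
\bigoplus_{D_1+\cdots+D_k=D}F_{n_1}^{(D_1)}\otimes\cdots\otimes F_{n_k}^{(D_k)}
=(F_{n_1}\otimes\cdots\otimes F_{n_k})^{(D)},
$$
where $\deg D_i=n_i$. Therefore $P_n^{(D)}=\Harr(B)_D$.

Let $D=D'+D''$, where $D'=n'[a]$, and $D''$ has degree $n''$ and does not contain
$a$. We claim that the product $B_{D'}\otimes B_{D''}\to B_D$ is a
quasi-isomorphism. Choose a point of $\C^{n'}\times\C^{n''}$ over $(D',D'')$. Its
stabilizer in $S_n$ is contained in $S_{n'}\times S_{n''}$. So the coproduct
$$
\Lambda^n(\g[t])\longrightarrow\Lambda^{n'}(\g[t])\otimes\Lambda^{n''}(\g[t])
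$$
becomes an isomorphism after completion at $D$ and at $(D',D'')$ respectively. Put
$$
N_j=\Lambda^{n'}(\g[t])/\m_{D'}^j,\qquad N_j'=\Lambda^{n''}(\g[t])/\m_{D''}^j .
$$
Then $B_{D'}$, $B_{D''}$ and $B_D$ are the direct limits over $j$ of the duals of
the chain complexes of $(\g[z],\g)$ with coefficients in $N_j$, $N_j'$ and
$N_j\otimes N'_j$. The modules $N_j$ and $N_j'$ satisfy the hypotheses of
Proposition~\ref{fact}, and their homology is finite dimensional. The claim
follows.

Let $B^a\subset B$ be the subalgebra corresponding to the multiples of $[a]$. By the
claim, the product map $\bigotimes_aB^a\to B$ is a quasi-isomorphism. By
\ref{harrison}(a) and (c), $\Harr(B)=\bigoplus_a\Harr(B^a)$. So $P_n^{(D)}=0$ unless
$D$ is a multiple of a point. \qed

\subsubsection{}\label{free}
\Cor Let $\overline P_n=\bigoplus_r\overline P{}_n^r$ be the kernel of $\partial$ on
$P_n$. Then $\overline P_n$ is finite dimensional,
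$P_n=\C[\pi_1]\otimes\overline P_n$, and
$$
H_0^{r+1}(L_n)=H^1_0(P_n^r)=\pi_1^{-1}\C[\pi_1^{-1}]\otimes\overline P{}_n^r .
$$
\pf
The operator $\partial$ is locally nilpotent and $[\partial,\pi_1]=n$. This gives the
decomposition of $P_n$. In the same way $R_n=\C[\pi_1]\otimes\overline R_n$, where
$\overline R_n$ is the ring of translation invariant symmetric polynomials. It is a
polynomial ring with generators of degrees $2,\ldots,n$, and these generators cut
out the small diagonal. By Proposition~\ref{support}, the finitely generated
$\overline R_n$-module $\overline P_n$ has finite length. So each $P_n^r$ has local
cohomology only in degree one, and the formula follows. \qed

\subsection{}\label{bounds}
\Prop (i) If $\overline P{}_n^r$ is nonzero in $z$-degree $e$, then
$n\le h(r+1)/2$ and $n-r\le e\le1+n(n-1)/h$.

(ii) $\overline P{}_n^0=0$ for $n\ge2$. The space $\overline P{}_1^0$ is one
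dimensional, of $z$-degree $1$.

(iii) $\overline P{}_n^1=0$ for $n\ne h$. The space $\overline P{}_h^1$ is either
zero or one dimensional of $z$-degree $h$.
\pf
The local cohomology of $C_{n_1}\otimes\cdots\otimes C_{n_k}$ over $R_n$ may be
computed over the finite extension $R_{n_1}\otimes\cdots\otimes R_{n_k}$. So it is
the tensor product of the $H^\bullet_0(C_{n_i})$. By Lemma~\ref{local}(i), the
local cohomology of the complex \eqref{pieces} vanishes in degrees below
$$
k-1+\sum_{i=1}^k\lceil2n_i/h\rceil\ \ge\ \max(2n/h,\,2k-1),
$$
and its $z$-degrees are at most $\sum_in_i(n_i-1)/h\le n(n-1)/h$. Together with
Corollary~\ref{free} this gives the two upper bounds in (i). The lower bound was
noted in~\ref{harrison}.

The same estimate shows that the terms with $k\ge2$ have no local cohomology in
degrees $\le2$. So for $r=0,1$ we obtain an embedding of graded $R_n$-modules
\begin{equation}\label{emb}
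\pi_1^{-1}\C[\pi_1^{-1}]\otimes\overline P{}_n^r\hookrightarrow H_0^{r+1}(C_n).
\end{equation}
Now (ii) follows from Lemma~\ref{local}(ii) and the equality $L_1=C_1$. The same
lemma gives $\overline P{}_n^1=0$ for $n\ne2,h$.

Let $h>2$. A nonzero homogeneous $v\in\overline P{}_2^1$ would have $z$-degree at
least $1$. Then $\pi_1^{-1}\otimes v$ would have nonnegative $z$-degree, contrary to
Lemma~\ref{local}(iii).

Finally suppose that $\overline P{}_h^1\ne0$. By \eqref{emb} and
Lemma~\ref{local}(iv), its socle over $\overline R_h$ is one dimensional, of
$z$-degree $h$. The component of top $z$-degree lies in the socle. By (i), the only
other possible $z$-degree is $h-1$. Since $\overline R_h$ has no elements of degree
one, the component of $z$-degree $h-1$ also lies in the socle, and so it vanishes.
\qed

\subsection{}
{\bf Proof of Theorem~\ref{thmA}.}
By Corollary~\ref{free}, $\Harr(A')_n$ is a free $\C[\partial]$-module on a space
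$E_n\cong(\overline P_n)^*$. Put $E=\bigoplus_{n\ge1}E_n$. It satisfies (i) by
Corollary~\ref{free} and Proposition~\ref{bounds}(i).

We construct $M$ by induction on $n$. Suppose that we have a dg algebra
$M'=\Sym(\C[\partial]\otimes E_{<n})$ with decomposable differential, and a map
$\varphi:M'\to A'$ which commutes with $\partial$ and is a quasi-isomorphism in
$w$-degrees less than $n$. In $w$-degree $n$, the map $\varphi$ is a
quasi-isomorphism on the terms of length $\ge2$ of the Harrison complexes. Moreover
$\Harr(M')_n=0$ by \ref{harrison}(b). So the homology of the cone of $M'_n\to A'_n$
is isomorphic, as a $\C[\partial]$-module, to
$\Harr(A')_n=\C[\partial]\otimes E_n$.

Represent each element $y$ of a homogeneous basis of $E_n$ by a pair
$(m,x)\in M'_n\oplus A'_n$ with $Qm=0$ and $Qx=\varphi(m)$. Adjoin the generators
$\partial^ky$ to $M'$, and put
$$
Q(\partial^ky)=\partial^km,\qquad\varphi(\partial^ky)=\partial^kx .
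$$
The element $m$ is decomposable, and the extended map is a quasi-isomorphism in
$w$-degrees at most $n$. In the limit we obtain $M\to A'\subset A$.

It remains to prove (ii). By Proposition~\ref{bounds}(ii) there is exactly one
generator of charge zero, and it has $n=e=1$. The corresponding component of $A$ is
spanned by $X$, so we may identify this generator with $X$. There are no generators
of negative charge. Hence the part of $M$ of charge zero is the polynomial ring
$M^0=\C[X,\partial X,\ldots]$.

By Proposition~\ref{bounds}(iii) there is at most one generator $\xi$ of charge one,
and it has $n=e=h$. The only monomial in $M^0$ with these degrees is $X^h$, so
$Q\xi=\kappa X^h$ for a scalar $\kappa$. If $\xi$ were absent, or if $\kappa=0$, then
$M^0$ would embed in $H(\g)$. But $X^{\dim\g+1}=0$ in $A$, since the $b_0^a$ are odd.
So $\xi$ exists and $\kappa\ne0$, and we rescale $\xi$ to make $\kappa=1$. \qed

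\subsubsection{}
{\bf Proof of Theorem~\ref{thmB}.}
The algebra $M$ vanishes in negative charge. Its part of charge one is the free
$M^0$-module on the elements $\partial^k\xi$, and
$Q(\partial^k\xi)=\partial^k(X^h)$. This gives the first two statements.

The quotient ring has a basis consisting of the monomials
$\prod_k(\partial^kX)^{a_k}$ with $a_k+a_{k+1}\le h-1$ for all $k$ (see [Le], [BMS]).
Since $\partial^kX$ has spin $k+2$, these monomials correspond to partitions with no
part equal to $1$ in which any two consecutive integers together occur at most
$h-1$ times. By Gordon's theorem [G], their generating function is the stated
product. \qed

\subsubsection{}
\Cor For each $r\ge0$ there is a constant $K$, depending on $\g$ and $r$, such that
the component of $H(\g)$ of charge $r$ and spin $s$ has dimension at most
$K(1+s)^rp(s)$. Here $p(s)$ is the number of partitions of $s$.
\pf
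A monomial of charge $r$ in $M$ is the product of a monomial in $M^0$ and at most $r$
derivatives of generators of charges $1,\ldots,r$. There are finitely many such
generators. \qed

\subsubsection{}
\Rem For $\mathfrak{sl}_2$, Theorem~\ref{thmB} gives the Rogers--Ramanujan series
$\sum_nq^{n^2+n}/(q;q)_n$. This is the part of charge zero in Khan's formula ([Kh],
Corollary~1.2). When $n(n-1)<h$, Theorem~\ref{thmA} allows only generators of
$z$-degree $0$ or $1$. This agrees with the generators $\operatorname{tr}(b_0^{2i+1})$
and $\operatorname{tr}(b_0^{2i+1}c_1)$ which he found for $\mathfrak{sl}_N$ as
$N\to\infty$.

\appendix
\section{The chiral ring}

\subsection{}
Write $b=b_0$ and $c=c_1$. Let $T$ be the quotient of the exterior algebra
$\Lambda(b^a,c^a)$ by the components of $[b,b]$, $[b,c]$ and $[c,c]$. Cachazo,
Douglas, Seiberg and Witten conjectured that $T^\g=\C[X]/(X^h)$. Particular types were
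treated in [CDSW], [W] and [EK], and Kumar [Ku2] proved for all $\g$ that $X$
generates $T^\g$. This statement is the part $e=n$ of Theorem~\ref{thmB}.

\subsubsection{}
\Cor For every simple $\g$ we have $T^\g=\C[X]/(X^h)$.
\pf
The cochains in $A$ with $e=p$ form the algebra $\Lambda(b^a,c^a)^\g$, and all of them
are cocycles. The cochains with $e=p+1$ are linear in $b_1$ and $c_2$. The elements
$Qb_1$ and $Qc_2$ are nonzero multiples of $[b,c]$ and $[c,c]$. So the part of $H(\g)$
with $e=p$ is
$$
H'=\bigl(\Lambda(b^a,c^a)/([b,c],[c,c])\bigr)^\g ,
$$
which maps onto $T^\g$. By Theorem~\ref{thmB}, $T^\g$ vanishes for $p>n$. By the
symmetry between $b$ and $c$ it vanishes for $p<n$ as well.

Let $J\subset\Lambda(c^a)$ be the ideal generated by the components of $[c,c]$. By a
theorem of Kostant [K1], $J$ is complementary in degree $n$ to the eigenspace on which
the Casimir operator of the Killing form equals $n$. So $J_n$ has no constituent in
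common with the dual of $(\Lambda(c^a)/J)_n$. It follows that imposing $[b,b]=0$ does
not change the invariants with $p=n$. Thus $T^\g$ is the part of $H'$ of charge zero,
and this is $\C[X]/(X^h)$ by Theorem~\ref{thmB}. \qed

\section*{References}

\noindent
[BD] A.~Beilinson, V.~Drinfeld. {\it Chiral algebras.} Amer. Math. Soc. Colloq. Publ.
{\bf 51} (2004).

\noindent
[BMS] C.~Bruschek, H.~Mourtada, J.~Schepers. {\it Arc spaces and the Rogers--Ramanujan
identities.} Ramanujan J. {\bf 30} (2013), 9--38.

\noindent
[CDSW] F.~Cachazo, M.~Douglas, N.~Seiberg, E.~Witten. {\it Chiral rings and anomalies in
supersymmetric gauge theory.} JHEP {\bf 12} (2002), 071.

\noindent
[D] M.~Demazure. {\it A very simple proof of Bott's theorem.} Invent. Math. {\bf 33}
(1976), 271--272.

\noindent
[EK] P.~Etingof, V.~Kac. {\it On the Cachazo--Douglas--Seiberg--Witten conjecture for
simple Lie algebras.} Preprint (2003).

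\noindent
[FG] J.~Francis, D.~Gaitsgory. {\it Chiral Koszul duality.} Selecta Math. {\bf 18}
(2012), 27--87.

\noindent
[FGT] S.~Fishel, I.~Grojnowski, C.~Teleman. {\it The strong Macdonald conjecture and
Hodge theory on the loop Grassmannian.} Ann. of Math. {\bf 168} (2008), 175--220.

\noindent
[G] B.~Gordon. {\it A combinatorial generalization of the Rogers--Ramanujan identities.}
Amer. J. Math. {\bf 83} (1961), 393--399.

\noindent
[GL] H.~Garland, J.~Lepowsky. {\it Lie algebra homology and the Macdonald--Kac formulas.}
Invent. Math. {\bf 34} (1976), 37--76.

\noindent
[K1] B.~Kostant. {\it Eigenvalues of a Laplacian and commutative Lie subalgebras.}
Topology {\bf 3} (1965), suppl.~2, 147--159.

\noindent
[K2] B.~Kostant. {\it Powers of the Euler product and commutative subalgebras of a Lie
algebra.} Invent. Math. {\bf 158} (2004), 181--226.

\noindent
[Kh] A.~Z.~Khan. {\it Lie algebra cohomology and Seiberg--Witten theory.} Preprint
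arXiv:2611.29713 (2026).

\noindent
[Ku1] S.~Kumar. {\it Kac--Moody groups, their flag varieties and representation theory.}
Progr. Math. {\bf 204}, Birkh\"auser (2002).

\noindent
[Ku2] S.~Kumar. {\it On the Cachazo--Douglas--Seiberg--Witten conjecture for simple Lie
algebras.} J. Amer. Math. Soc. {\bf 21} (2008), 797--808.

\noindent
[Le] H.~Levi. {\it On the structure of differential polynomials and on their theory of
ideals.} Trans. Amer. Math. Soc. {\bf 51} (1942), 532--568.

\noindent
[LV] J.-L.~Loday, B.~Vallette. {\it Algebraic operads.} Grundlehren {\bf 346}, Springer
(2012).

\noindent
[N] W.~Niu. {\it Local operators of 4d $N=2$ gauge theories from the affine
Grassmannian.} Adv. Theor. Math. Phys. {\bf 26} (2022).

\noindent
[Q] D.~Quillen. {\it Rational homotopy theory.} Ann. of Math. {\bf 90} (1969), 205--295.

\noindent
[T] C.~Teleman. {\it Lie algebra cohomology and the fusion rules.} Comm. Math. Phys.
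{\bf 173} (1995), 265--311.

\noindent
[W] E.~Witten. {\it Chiral ring of $Sp(N)$ and $SO(N)$ supersymmetric gauge theory in four
dimensions.} Chinese Ann. Math. Ser. B {\bf 24} (2003), 403--414.

\end{document}
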